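\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{theoremA}{Theorem}
\renewcommand{\thetheoremA}{\Alph{theoremA}}
\newtheorem{corollaryA}[theoremA]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\lra}{\longrightarrow}
\newcommand{\noi}{\noindent}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\FF}{\mathbf{F}}
\newcommand{\AAA}{\mathbf{A}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\JJ}{\mathcal{J}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\frb}{\mathfrak{b}}
\newcommand{\eps}{\epsilon}
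\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Bl}{Bl}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Irrational Seshadri Constants over the Rational Numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

Whether Seshadri constants can be irrational was for a long time one of the basic open questions about local positivity (see \cite{PAG}, Remark 5.1.13). These invariants were introduced by Demailly \cite{Demailly}, and it was shown in \cite{DKMS} and \cite{HH} that irrational values would follow from standard conjectures on plane curves. Unconditional examples appeared only this year. The first is due to Laface and Ugaglia \cite{LU}, who built on work of Dionne and Roth \cite{DR}, and it was extended to an infinite series by Malara, Merta, Szpond and Zieli\'nski \cite{MMSZ}. After OpenAI's proof of Nagata's conjecture (\cite{OpenAI}, see also \cite{Tevelev}, \cite{Ito}), Rollenske \cite{Rollenske} found examples of Picard number one.

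Each of these constructions involves a very general choice, of the point or of the surface: one has to avoid countably many proper subvarieties of a parameter space. Such a union may contain every algebraic point. So the arguments do not say whether irrational Seshadri constants occur over $\overline{\QQ}$, let alone over $\QQ$. Yet it is at algebraic points that Seshadri constants have their arithmetic meaning, as the exponents in the generalization of Roth's theorem due to McKinnon and Roth \cite{MR}.

Our purpose here is to settle the rationality question over $\QQ$, and in fact over every field that is not algebraic over a finite field. The simplest example is the following. Blow up the plane at the twenty points
\[
(t^2, t^5) \quad (t = \pm 1, \ldots, \pm 9), \qquad (0, 19), \qquad (0,-19).
\]
Then the class of quintics through these points is ample, and its Seshadri constant at the point at infinity of the vertical axis is $\sqrt 5$. To our knowledge this is the first irrational Seshadri constant of an ample divisor at an algebraic point of a variety defined over a number field.

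To state the results in general we need some notation. Given an ample divisor $L$ on a smooth projective surface $X$ over a field $k$, and a point $o \in X(k)$, one sets
\[
\eps(L;o) \ = \ \inf_{\Gamma \ni o} \ \frac{(L \cdot \Gamma)}{\mult_o \Gamma},
\]
the infimum being taken over irreducible curves defined over $\bar k$. Equivalently, $\eps(L;o)$ is the largest $s$ for which $L - sE_o$ is nef on $\Bl_o(X)$, where $E_o$ is the exceptional curve. It is unchanged by field extension, and it is at most $\sqrt{L^2}$.

Fix an integer $n \ge 5$. Let $x,z$ be affine coordinates on $\PP^2$, and let $o$ be the point at infinity common to the lines $x = \text{const}$. Put $\beta = 0$ if $\operatorname{char} k \ne 2$, and $\beta = 1$ if $\operatorname{char} k = 2$. By a \textit{symmetric configuration} we mean a set of $4n$ distinct points
\[
(x_i, z_i), \quad (x_i, -z_i - \beta) \qquad (1 \le i \le 2n),
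\]
with the $x_i$ distinct. We denote by $X$ the blow-up of $\PP^2$ at these points, by $H$ the pull-back of a line, and by $E$ the sum of the exceptional curves. The divisor that concerns us is
\[
L \ = \ nH - E, \qquad \text{with} \quad L^2 = n(n-4).
\]
Since $(n-3)^2 < n(n-4) < (n-2)^2$, the number $\sqrt{L^2}$ is irrational.

\begin{theoremA}\label{ThmA}
Let $p \ge 4n-1$ be a prime. There is an integer $e \ge 1$ with the following property. If $m$ is a non-zero integer such that $p^{e+1}$ divides $m^2$, and if $X$ is the blow-up of $\PP^2_{\QQ}$ at the points
\[
(i^2, \pm i^n) \quad (1 \le i \le 2n-1), \qquad (0, \pm m),
\]
then $L$ is ample and
\[
\eps(L;o) \ = \ \sqrt{n(n-4)}.
\]
When $n = 5$ and $p = 19$ one can take $e = 1$.
\end{theoremA}
\noi The exponent $e$ is read off from the powers of a $2 \times 2$ integer matrix. Over other fields we have:

\begin{theoremA}\label{ThmB}
Let $k$ be a field that is not algebraic over a finite field. Then the symmetric configurations $(x_i,z_i) \in k^{4n}$ for which $L$ is ample and $\eps(L;o) = \sqrt{n(n-4)}$ are Zariski dense in $\AAA^{4n}$. If $k = \QQ$ or $k = \FF_p(t)$, they include all the $k$-points of a non-empty open subset of $K^{4n}$, where $K$ is a suitable non-archimedean completion of $k$.
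\end{theoremA}
\noi Thus the countably many conditions implicit in the words ``very general'' can be replaced by a congruence. Letting $n$ vary, we obtain the exact set of values.

\begin{corollaryA}\label{CorC}
For $k$ as in Theorem \ref{ThmB}, the Seshadri constants of ample $\QQ$-divisors at $k$-points of smooth projective surfaces over $k$ are precisely the square roots of the positive rational numbers.
\end{corollaryA}

There is also a consequence for Castelnuovo--Mumford regularity. Cutkosky \cite{Cutkosky} constructed space curves whose ideal sheaves have irrational asymptotic regularity. For finite schemes, Nagata's conjecture supplies examples consisting of very general points. We find that a single rational point can support such a scheme.

\begin{corollaryA}\label{CorD}
For $k$ as in Theorem \ref{ThmB}, there is an ideal sheaf $\JJ$ on $\PP^3_k$, whose zero-locus is one $k$-point, such that $\lim_{j \to \infty} \reg(\JJ^j)/j$ is irrational.
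\end{corollaryA}

The proofs run as follows. The surface $\Bl_o(X)$ is a double cover of a blown-up Hirzebruch surface $Y$, and the problem is to show that one irrational class $\Theta$ on $Y$ is nef. We write $\Theta$ as a limit of multiples of fibre classes by iterating a birational map $\Phi$ of a parameter space, and for this the orbit of $Y$ must never return to the hypersurface on which it starts. The main point is that $\Phi$ is a product of two involutions, one of which fixes this hypersurface pointwise. So an orbit that returns is periodic, and periodic points can be excluded from an open set by a non-archimedean estimate.

Several ingredients come from earlier work. Irrational nef classes were obtained by iterating Cremona transformations by Lesieutre \cite{Lesieutre}. The iteration used here, which alternates elementary transformations with the exchange of the rulings of a quadric, is the one in \cite{LU} and \cite{MMSZ} (compare \cite{DR}). Those authors carry it out on explicit dihedral orbits, but they reach a Seshadri constant only after deforming to a very general fibre. We replace the deformation by a double cover. Passing to a ramification point of a cyclic cover is also the mechanism of \cite{Rollenske}, where the input is a very general valuation. The estimate for periodic points is a form of Skolem's method (see \cite{Poonen}, and \cite{LRL} for positive characteristic).

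The paper has three sections. The reduction to $Y$, including the ampleness of $L$, occupies \S 1. In \S 2 we construct the two involutions and prove that $\Theta$ is nef at non-periodic points. Periodic points are studied in \S 3, where the results stated above are deduced.

\section{Reduction to a Ruled Surface}

This section translates the computation of $\eps(L;o)$ into a question of nefness on a blown-up ruled surface. Curves are always taken over an algebraic closure of the ground field, and we use the same symbol for a divisor class and for its pull-back to a blow-up.

For $u \in k$, let $S_u$ be the ruled surface obtained by gluing $\AAA^1_x \times \PP^1_w$ to $\AAA^1_\xi \times \PP^1_{\tilde w}$ according to the rule
\begin{equation}\label{gluing}
\xi = \frac 1x, \qquad \frac{1}{\tilde w} \ = \ \frac{x^2}{w} - ux .
\end{equation}
Write $F$ for the class of a fibre and $\Sigma$ for the section $w = \tilde w = 0$. To first order along $\Sigma$ one has $\tilde w = w/x^2$. Hence $\Sigma^2 = 2$, and by adjunction the canonical class of $S_u$ is $-2\Sigma$. We put
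\[
\rho \ = \ \Sigma - 2F .
\]
The surface $S_0$ is the Hirzebruch surface $\FF_2$, and on it $\rho$ is the class of the negative section $R = \{ w = \infty \}$.

Consider next a point
\[
P \ = \ (x_1, \ldots, x_{2n}; \, w_1, \ldots, w_{2n}; \, u) \ \in \ \AAA^{4n+1},
\]
which we abbreviate to $(x_i;w_i;u)$. If the $x_i$ are distinct, let $Y_P$ be the blow-up of $S_u$ at the $2n$ points $(x_i,w_i)$, and let $G = \sum G_i$ be the sum of the exceptional curves. The canonical class of $Y_P$ is
\begin{equation}\label{canonical}
\kappa \ = \ -2\Sigma + G \ = \ -2\rho - 4F + G.
\end{equation}
Define $\lambda > 1$ by $\lambda + \lambda^{-1} = n-2$, so that $\lambda - \lambda^{-1} = \sqrt{n(n-4)}$. When $u = 0$ we introduce on $Y_P$ the classes
\[
Q \ = \ R + nF - G, \qquad \Theta \ = \ Q + \lambda^{-1} R .
\]

The ampleness of $L$ will require a mild condition on the points. Here and below, $q_j$ stands for a polynomial in $x$ of degree $\le j$.

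\begin{definition}\label{admissible}
The points $(x_i,w_i)$ are \textit{admissible} if:
\begin{enumerate}
\item[(i).] no curve $w = q_2$ contains $n$ of them; and
\item[(ii).] there is no irreducible curve $w^2 + q_2 w + q_4 = 0$ whose multiplicities at these points add up to $2n$.
\end{enumerate}
\end{definition}

\begin{remark}\label{adm.general}
An irreducible curve as in (ii) has arithmetic genus one in $S_0$. So it has at most one singular point, necessarily a double point, and it would have to contain at least $2n-1 \ge 9$ of the given points. The curves in (i) and (ii) depend on three and eight parameters respectively. Therefore admissibility holds outside a proper Zariski closed subset of $\AAA^{4n}$, defined over the prime field. \qed
\end{remark}

\begin{proposition}\label{reduction}
Given a symmetric configuration, put $w_i = z_i^2 + \beta z_i$ and $P = (x_i;w_i;0)$. Assume that the points $(x_i,w_i)$ are admissible, and that $\Theta$ is nef on $Y_P$. Then $L$ is ample, and $\eps(L;o) = \sqrt{n(n-4)}$.
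\end{proposition}

\begin{proof}
The surface $\Bl_o(\PP^2)$ is the union of $\AAA^1_x \times \PP^1_z$ and $\AAA^1_\xi \times \PP^1_{\tilde z}$, where $\tilde z = z/x$, and $E_o$ is the section $z = \infty$. The formulas
\[
w = z^2 + \beta z, \qquad \tilde w = \tilde z^2 + \beta \xi \tilde z
\]
define a finite map of degree two from this surface to $S_0$. Its fibre over $(x_i,w_i)$ consists of the two reduced points $(x_i,z_i)$ and $(x_i,-z_i-\beta)$. So it lifts to a finite map $\pi : \Bl_o(X) \lra Y_P$, with
\[
\pi^* R = 2E_o, \qquad \pi^* F = H - E_o, \qquad \pi^* G = E.
\]
It follows that $\pi^* Q = L - (n-2)E_o$, and hence that
\[
\pi^* \Theta \ = \ L - \sqrt{n(n-4)} \cdot E_o .
\]
This class is nef, so every irreducible curve $\Gamma_0 \subset X$ satisfies
\begin{equation}\label{sesh.ineq}
(L \cdot \Gamma_0) \ \ge \ \sqrt{L^2} \cdot \mult_o \Gamma_0 .
\end{equation}
It remains only to prove that $L$ is ample.

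If it is not, then by (\ref{sesh.ineq}) and Nakai's criterion there is an irreducible curve $\Gamma_0$ with $(L \cdot \Gamma_0) = 0$, and $\Gamma_0$ does not pass through $o$. Its image $\Gamma \subset Y_P$ satisfies $(\Gamma \cdot R) = (\Gamma \cdot Q) = 0$. As $(G_i \cdot Q) = 1$, the curve $\Gamma$ is not one of the $G_i$. Therefore
\[
\Gamma \ \equiv \ d\Sigma - \sum m_i G_i, \qquad d \ge 1, \quad m_i \ge 0, \quad \sum m_i = nd.
\]
The class $d\Sigma$ has arithmetic genus $(d-1)^2$, and so
\begin{equation}\label{genus}
\sum m_i(m_i - 1) \ \le \ 2(d-1)^2 \ = \ 2d(d-2) + 2.
\end{equation}
By the Cauchy--Schwarz inequality the left side is at least $\tfrac n2 d(d-2)$, which rules out $d \ge 4$. If $d = 3$, it is at least $\sum (2m_i - 2) = 2n \ge 10$, and again (\ref{genus}) fails. Thus $d \le 2$. The image of $\Gamma$ in $S_0$ is disjoint from $R$, so it has an equation $w = q_2$ or $w^2 + q_2w + q_4 = 0$. Either case contradicts admissibility.
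\end{proof}

\section{Two Involutions}

We now construct isomorphisms among the surfaces $Y_P$, and use them to give a criterion for $\Theta$ to be nef. When two of these surfaces have been identified, subscripts indicate to which of them a class belongs.

The first involution is defined on all of $\AAA^{4n+1}_{\ZZ}$ by
\[
\tau(x_i;w_i;u) \ = \ (x_i - uw_i; \, w_i; \, -u).
\]
It restricts to the identity on the hyperplane $u = 0$. Elsewhere it exchanges the rulings of a quadric:

\begin{lemma}\label{tau}
Suppose that $u(P) \ne 0$, and that both $Y_P$ and $Y_{\tau P}$ are defined. Then there is an isomorphism $Y_P \cong Y_{\tau P}$ under which
\[
F_{\tau P} = F_P + \rho_P, \qquad \rho_{\tau P} = -\rho_P .
\]
\end{lemma}

\begin{proof}
Put $y = x - uw$. From (\ref{gluing}) one finds that $1/y = \xi + u \tilde w$. Hence $(x,y)$ is an isomorphism of $S_u$ with $\PP^1 \times \PP^1$, taking $\Sigma$ to the diagonal. It carries the centres of the blow-up to the points $(x_i,y_i)$, where $y_i = x_i - uw_i$. The same construction applied to $\tau P$ gives the points $(y_i,x_i)$. Exchanging the factors therefore identifies $Y_P$ with $Y_{\tau P}$, in such a way that $\Sigma_{\tau P} = \Sigma_P$ and $F_{\tau P} = \Sigma_P - F_P$.
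\end{proof}

The second involution is the elementary transformation centred at all $2n$ points. To express it in coordinates, suppose that the $x_i$ are distinct and that the $2n \times 2n$ determinant
\[
\delta(P) \ = \ \det \big( \, 1, \, x_i, \ldots, x_i^{n-1}, \, w_i, \, w_i x_i, \ldots, w_i x_i^{n-1} \, \big)_{1 \le i \le 2n}
\]
is non-zero. Then there are unique polynomials $A, C$ of degree $\le n-1$, and unique monic polynomials $B, D$ of degree $n$, such that
\begin{equation}\label{ABCD}
B(x_i) = w_i A(x_i), \qquad C(x_i) = w_i D(x_i) \qquad (1 \le i \le 2n).
\end{equation}
The polynomial $BD - AC$ is monic of degree $2n$ and vanishes at every $x_i$. Thus
\begin{equation}\label{det}
BD - AC \ = \ \Pi, \qquad \text{where} \quad \Pi(x) = \prod (x - x_i).
\end{equation}
Let $\UU \subset \AAA^{4n+1}_{\ZZ}$ be the open subscheme on which the differences $x_i - x_j$, the determinant $\delta$ and the values $A(x_i)$ are all invertible. The coefficients of $A,B,C,D$ are regular functions on $\UU$. Denote by $c$ the coefficient of $x^{n-1}$ in $A$, and set
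\[
v \ = \ u - c, \qquad \sigma(x_i;w_i;u) \ = \ \Big( x_i; \ -\frac{D(x_i)}{A(x_i)}; \ v \Big).
\]

\begin{lemma}\label{sigma}
\begin{enumerate}
\item[(i).] The map $\sigma$ is an involution of $\UU$. It replaces $(A,B,C,D)$ by $(-A,D,-C,B)$, and it exchanges the functions $u$ and $v$.
\item[(ii).] For $P \in \UU(k)$ there is an isomorphism $Y_P \cong Y_{\sigma P}$ under which
\[
F_{\sigma P} = F_P, \qquad \rho_{\sigma P} \ = \ \rho_P + nF_P - G_P \ = \ -\rho_P + (n-4)F_P - \kappa .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
As $\UU$ is reduced, it is enough to check (i) at points with values in a field. Write $w_i^\sigma = -D(x_i)/A(x_i)$. By (\ref{ABCD}),
\begin{equation}\label{ABCD.sigma}
D(x_i) = - w_i^\sigma A(x_i), \qquad -C(x_i) = w_i^\sigma B(x_i).
\end{equation}
Suppose that $f,g$ are polynomials of degree $< n$ with $f(x_i) = w_i^\sigma g(x_i)$ for all $i$. Then $fA + gD$ and $fB + gC$ have degree $< 2n$ and vanish at every $x_i$, so they are zero. In view of (\ref{det}), this forces $f = g = 0$. Therefore $\delta(\sigma P) \ne 0$, and (\ref{ABCD.sigma}) shows that the polynomials attached to $\sigma P$ are $(-A,D,-C,B)$. In particular $\sigma P \in \UU$ and $c(\sigma P) = -c(P)$. The rest of (i) follows.

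For (ii), consider the birational map $S_u \dashrightarrow S_v$ over $\PP^1$ given by
\[
w^\sigma \ = \ \frac{Dw - C}{B - Aw}.
\]
Its matrix has determinant $\Pi$, which has simple zeroes. At $x = x_i$ the kernel of the matrix is the point $w_i \in \PP^1$, and its image is $w_i^\sigma$. So over $\AAA^1_x$ the map blows up the points $(x_i,w_i)$, and contracts the fibres through them to the points $(x_i,w_i^\sigma)$.

We claim that it is an isomorphism near the fibre $\xi = 0$. Write
\[
A = x^{n-1}A_1, \quad B = x^n B_1, \quad C = x^{n-1}C_1, \quad D = x^n D_1,
\]
where $A_1,\ldots,D_1$ are polynomials in $\xi$, with $A_1(0) = c$ and $B_1(0) = D_1(0) = 1$. Put $\eta = 1/\tilde w$ and $\eta^\sigma = 1/\tilde w^\sigma$. Then (\ref{gluing}) reads $1/w = u\xi + \eta \xi^2$ on $S_u$, and $1/w^\sigma = v\xi + \eta^\sigma \xi^2$ on $S_v$. Substituting, we get
\[
\eta^\sigma \ = \ \frac{B_1 \eta + \xi^{-1}(uB_1 - A_1 - vD_1) + v\xi C_1 (u + \eta \xi)}{D_1 - \xi^2 C_1 (u + \eta \xi)} .
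\]
Since $v = u - c$, the polynomial $uB_1 - A_1 - vD_1$ is divisible by $\xi$. So this is a fractional linear transformation of $\eta$ whose coefficients are regular at $\xi = 0$, where it reduces to a translation. The claim follows.

Thus $Y_P \cong Y_{\sigma P}$, with $F_{\sigma P} = F_P$ and $G_{\sigma P} = 2nF_P - G_P$. The formulas for $\rho_{\sigma P}$ come from applying (\ref{canonical}) on both surfaces.
\end{proof}

Let $\Phi = \sigma \circ \tau$, so that $\Phi$ is defined at $P$ when $\tau P \in \UU$. The main result of this section is:

\begin{proposition}\label{nef}
Let $P \in \UU(k)$ be a point with $u(P) = 0$. Assume that $P_j = \Phi^j(P)$ is defined for every $j \ge 0$, and that $P_j \ne P$ for every $j \ge 1$. Then $\Theta$ is nef on $Y_P$.
\end{proposition}

\begin{proof}
We show first that $u(P_r) \ne 0$ for all $r \ge 1$. Suppose to the contrary that $u(P_r) = 0$. We assert that then
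\[
P_{r+j} \ = \ \tau P_{r-j} \qquad (0 \le j \le r).
\]
For $j = 0$ this holds because $\tau$ fixes the hyperplane $u = 0$. If it holds for some $j < r$, then
\[
P_{r+j+1} \ = \ \sigma \tau P_{r+j} \ = \ \sigma P_{r-j} \ = \ \tau P_{r-j-1},
\]
as required. Taking $j = r$ gives $P_{2r} = \tau P = P$, contrary to hypothesis.

Now $P_1 = \sigma P$, so $Y_P \cong Y_{P_1}$ by Lemma \ref{sigma}. For $j \ge 1$ we have just seen that Lemma \ref{tau} applies to $P_j$, and so $Y_{P_j} \cong Y_{\tau P_j} \cong Y_{P_{j+1}}$. By means of these isomorphisms we view $F_j = F_{P_j}$ and $\rho_j = \rho_{P_j}$, for $j \ge 1$, as classes on $Y_P$. Then $F_1 = F$ and $\rho_1 = Q$, and the two lemmas give
\[
F_{j+1} - F_j \ = \ \rho_j, \qquad \rho_{j+1} - \rho_j \ = \ (n-4)F_{j+1} - \kappa \qquad (j \ge 1).
\]
If we define $\rho_0 = -R$, then by Lemma \ref{sigma} the second relation holds also for $j = 0$. Subtracting two consecutive instances of it yields
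\[
\rho_{j+1} \ = \ (n-2)\rho_j - \rho_{j-1} \qquad (j \ge 1).
\]
The solution of this recursion with the given initial values is
\[
(\lambda - \lambda^{-1}) \, \rho_j \ = \ \lambda^j \, \Theta - \lambda^{-j} (Q + \lambda R).
\]
Since $F_{j+1} = F + \rho_1 + \cdots + \rho_j$, the classes $\lambda^{-j}F_{j+1}$ converge to a positive multiple of $\Theta$. Each $F_j$ is the class of a fibre of a morphism to $\PP^1$, and so is nef. Hence $\Theta$ is nef as well.
\end{proof}

\begin{remark} \textbf{(The locus $c = 0$).}\label{c.zero}
Some hypothesis on $P$ is needed. If $u = c = 0$, then $\deg A \le n-2$, and the proper transform of the section $w = B/A$ is a curve of class $Q$. In this case $(\Theta \cdot Q) = \lambda^{-2} - 1 < 0$. We will find our examples close to this locus. \qed
\end{remark}

\section{Periodic Points and Irrationality}

It remains to produce points that satisfy the hypotheses of Proposition \ref{nef}. We do this by studying $\Phi$ near the closed subscheme
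\[
\cZ \ = \ \{ u = v = 0 \} \ \subset \ \UU .
\]
The involution $\sigma$ preserves $\cZ$, and $\tau$ is the identity on it. So $\Phi^2$ is defined in a neighbourhood of $\cZ$, and restricts to the identity on $\cZ$.

We begin with the action of $\Phi^2$ in the normal directions. As $\tau$ is the identity on $u = 0$, there is a regular function $a$ on $\UU \cap \tau \UU$ such that $v \circ \tau = v + au$. Since $\sigma$ exchanges $u$ and $v$,
\[
u \circ \Phi \ = \ au + v, \qquad v \circ \Phi \ = \ -u .
\]
Hence at a point $P \in \cZ$, the map $\Phi^2$ acts to first order on $(u,v)$ by the matrix
\begin{equation}\label{M}
M(P) \ = \ \begin{pmatrix} a(\sigma P) & 1 \\ -1 & 0 \end{pmatrix} \begin{pmatrix} a(P) & 1 \\ -1 & 0 \end{pmatrix},
\end{equation}
which has determinant $1$ and trace $a(P)a(\sigma P) - 2$.

\begin{lemma}\label{multiplier}
Let $P$ be a point of $\cZ$ with values in a field. Then $\partial c/\partial w_1 \ne 0$ at $P$, and
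\[
a(P) \ = \ n - 2 - \deg A \ + \sum_{A(\alpha) = 0} \frac{B(\alpha)}{D(\alpha)},
\]
where the roots $\alpha$ of $A$ are counted with multiplicity.
\end{lemma}

\begin{proof}
Recall that if $\deg f \le 2n-1$, then the coefficient of $x^{2n-1}$ in $f$ is $\sum f(x_i)/\Pi'(x_i)$. Let a dot denote the derivative along a tangent vector to $\UU$ at $P$. Since $B$ is monic, the polynomial $f = A\dot B - B\dot A$ has degree $\le 2n-1$, and its coefficient of $x^{2n-1}$ is $-\dot c$.

Take first the vector $\partial/\partial w_1$. Differentiating $B(x_i) = w_iA(x_i)$ gives $f(x_1) = A(x_1)^2$, and $f(x_i) = 0$ for $i > 1$. Thus $\partial c/\partial w_1 = -A(x_1)^2/\Pi'(x_1) \ne 0$.

Take next the vector $\dot x_i = -w_i$, $\dot w_i = 0$. Since $v \circ \tau = -u - c \circ \tau$, we have $a(P) = -2 - \dot c$. This time differentiation gives
\[
f(x_i) \ = \ \big( BB' - B^2A'/A \big)(x_i).
\]
Therefore
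\[
-\dot c \ = \ n - \sum_i \operatorname{Res}_{x_i} \omega, \qquad \text{where} \quad \omega \ = \ \frac{B^2}{\Pi} \cdot \frac{dA}{A}.
\]
The residue of $\omega$ at infinity is $-\deg A$. At a root $\alpha$ of $A$ we have $B(\alpha)D(\alpha) = \Pi(\alpha) \ne 0$, so the residue there is $B(\alpha)/D(\alpha)$ times the multiplicity of $\alpha$. The formula now follows from the residue theorem.
\end{proof}

Let $K$ denote either $\QQ_p$ with $p$ odd, or a field of Laurent series over a finite field. We write $\OO$ for its ring of integers and $\varpi$ for a uniformizer.

\begin{theorem}\label{local}
Let $P_* \in \cZ(\OO)$, and put $M = M(P_*)$. Assume that $\tr M \not\equiv \pm 2 \pmod \varpi$, and that there are positive integers $\ell$ and $e$ such that
\[
M^\ell \equiv I \pmod{\varpi^e}, \qquad M^\ell \not\equiv I \pmod{\varpi^{e+1}}.
\]
Then $\Theta$ is nef on $Y_P$ for every $P \in \OO^{4n+1}$ satisfying
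\[
P \equiv P_* \pmod{\varpi^{e+1}}, \qquad u(P) = 0, \qquad c(P) \ne 0.
\]
\end{theorem}
\noi Since the residue field is finite, $\ell$ and $e$ exist whenever $M$ has infinite order.

\begin{proof}
The residue discs of $P_*$ and $\sigma P_*$ lie in $\UU(\OO)$. Each is preserved by $\tau$, because $u \equiv 0 \pmod \varpi$ on them, and $\sigma$ maps each to the other. So all the iterates $\Phi^j(P)$ are defined. By Proposition \ref{nef}, it suffices to show that $P$ is not periodic.

Write $M^\ell = I + \varpi^e N$. By the hypothesis on its trace, $M$ can be diagonalized over the integers of an unramified extension of $K$, with eigenvalues $\mu$ and $\mu^{-1}$. The elements $\mu^\ell - 1$ and $\mu^{-\ell} - 1$ differ by a unit factor, and $N \not\equiv 0 \pmod \varpi$. Hence $N \in \mathrm{GL}_2(\OO)$.

Write $P_* = (x_i^*;w_i^*;0)$. Lemma \ref{multiplier}, applied over the residue field, shows that $\partial c/\partial w_1$ is a unit at $P_*$. Therefore the functions
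\[
t_1 = u, \quad t_2 = v, \quad x_i - x_i^* \ \ (i \ge 1), \quad w_i - w_i^* \ \ (i \ge 2)
\]
form a system of formal coordinates $t = (t_1,\ldots,t_{4n+1})$ along $P_*$, and they identify its residue disc with $(\varpi\OO)^{4n+1}$. In these coordinates $\Phi^2$ is given by power series over $\OO$ without constant term. It is the identity on $t_1 = t_2 = 0$, so its linear part $J$ satisfies
\[
J = \begin{pmatrix} M & 0 \\ W & I \end{pmatrix}, \qquad
J^\ell = \begin{pmatrix} M^\ell & 0 \\ W(M^\ell - I)(M - I)^{-1} & I \end{pmatrix}
\]
for some matrix $W$ over $\OO$. As $\det(M - I) = 2 - \tr M$ is a unit, we see that $J^\ell \equiv I \pmod{\varpi^e}$.

Now substitute $t = \varpi^{e+1}y$. In the coordinates $y$, the map $\Psi = \Phi^{2\ell}$ has linear part $J^\ell$, and its terms of degree $d \ge 2$ are divisible by $\varpi^{(d-1)(e+1)}$. So $\Psi$ satisfies the hypotheses of Lemma \ref{Skolem} below. The point $P$ has coordinates $y \in \OO^{4n+1}$, with $y_2 = -c(P)/\varpi^{e+1} \ne 0$. By that lemma $P$ is not periodic under $\Psi$, and hence it is not periodic under $\Phi$.
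\end{proof}

Here is the estimate that was invoked above. Statements of this type are well known (compare \cite{Poonen}, \cite{LRL}). We give a proof which works in both characteristics. Denote by $\OO\langle y \rangle$ the ring of power series in $y = (y_1,\ldots,y_s)$ whose coefficients lie in $\OO$ and tend to zero. Let $\frb$ be the ideal $(y_1,y_2)$, and let $\mathbf y$ be the column vector with entries $y_1, y_2$.

\begin{lemma}\label{Skolem}
Consider a map $\Psi(y) = y + \varpi^e g(y)$, where $e \ge 1$ and $g = (g_1,\ldots,g_s) \in \OO\langle y \rangle^s$. Assume that $g_1, g_2 \in \frb$, and that the column with entries $g_1,g_2$ is congruent modulo $\varpi$ to $N \mathbf y$ for some $N \in \mathrm{GL}_2(\OO)$. Then $y_1 = y_2 = 0$ at every periodic point of $\Psi$ in $\OO^s$.
\end{lemma}

\begin{proof}
Composition with $\Psi$ is an operator on $\OO\langle y \rangle$ of the form $1 + \varpi^e \Delta$, with $\Delta$ linear over $\OO$. This operator preserves $\frb$, and since $\OO\langle y\rangle/\frb$ is torsion-free, so does $\Delta$. By hypothesis $\Delta \mathbf y \equiv N \mathbf y$ modulo $\varpi\frb$. Hence $\Delta^i \mathbf y \equiv N^i \mathbf y$ modulo $\varpi\frb$ for all $i$. For any $r \ge 1$ we have
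\[
\mathbf y \circ \Psi^r - \mathbf y \ = \ \sum_{i=1}^r \binom ri \varpi^{ei} \, \Delta^i \mathbf y .
\]
Exactly one of the scalars $\binom ri \varpi^{ei}$ has minimal valuation. In positive characteristic it is the first one that is non-zero. Over $\QQ_p$ it is the one with $i = 1$, because for $p$ odd and $i \ge 2$,
\[
\operatorname{ord}_p \binom ri \ \ge \ \operatorname{ord}_p r - \operatorname{ord}_p i \ > \ \operatorname{ord}_p r - (i-1).
\]
Call this scalar $\gamma$, and let $i_0$ be its index. Then
\[
\mathbf y \circ \Psi^r - \mathbf y \ = \ \gamma \cdot \big( N^{i_0} \mathbf y + \varpi \mathbf h \big),
\]
where the entries of $\mathbf h$ lie in $\frb$. At a point of $\OO^s$ with $\mathbf y \ne 0$, the maximum norms satisfy $\| N^{i_0} \mathbf y \| = \| \mathbf y \| > \| \varpi \mathbf h \|$. So such a point is not fixed by $\Psi^r$.
\end{proof}

We can now prove the results announced in the Introduction.

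\begin{proof}[Proof of Theorem \ref{ThmA}]
Take $K = \QQ_p$. Put $x_i = i^2$ for $1 \le i \le 2n-1$, and $x_{2n} = 0$. These numbers are distinct modulo $p$, since $p \ge 4n-1$. Consider the point
\[
P_* \ = \ (x_i; \, x_i^n; \, 0).
\]
Here $\delta(P_*)$ is a Vandermonde determinant, and hence a unit, while $A = 1$ and $B = x^n$. Thus $P_* \in \cZ(\ZZ_p)$. Lemmas \ref{sigma} and \ref{multiplier} give $a(P_*) = a(\sigma P_*) = n-2$, so that
\[
M = T^2, \qquad \text{where} \quad T = \begin{pmatrix} n-2 & 1 \\ -1 & 0 \end{pmatrix}.
\]
The integers $\tr M - 2 = n(n-4)$ and $\tr M + 2 = (n-2)^2$ are prime to $p$. The eigenvalues of $M$ are $\lambda^{\pm 2}$, so $M$ has infinite order. We choose $\ell$ and $e$ as in Theorem \ref{local}. When $n = 5$,
\[
T^9 \ = \ \begin{pmatrix} 6765 & 2584 \\ -2584 & -987 \end{pmatrix} \ = \ I + 19 \begin{pmatrix} 356 & 136 \\ -136 & -52 \end{pmatrix}.
\]
Squaring, and noting that $19$ does not divide $2 \cdot 136$, we see that for $p = 19$ one can take $\ell = 9$ and $e = 1$.

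The configuration in the theorem gives the point $P = (x_i;w_i;0)$ with $w_i = x_i^n$ for $i < 2n$, and $w_{2n} = m^2$. So $P \equiv P_* \pmod{p^{e+1}}$. Suppose that $c(P) = 0$. Then the polynomial $B - x^nA$ attached to $P$ has degree $\le 2n-2$ and vanishes at $x_1,\ldots,x_{2n-1}$. Therefore $B = x^n$ and $A = 1$, which contradicts $B(0) = m^2A(0)$. Thus $c(P) \ne 0$, and $\Theta$ is nef by Theorem \ref{local}.

In view of Proposition \ref{reduction}, we are left with checking admissibility. By Descartes' rule of signs, applied to the real part, a monic complex polynomial with at most $r$ terms has at most $r-1$ positive roots, counted with multiplicity. In particular $x^n - q_2$ cannot have $n - 1 \ge 4$ positive roots, and this proves \ref{admissible} (i).

Suppose that an irreducible curve $w^2 + q_2w + q_4 = 0$ has multiplicities $m_i$ at the points $(x_i,w_i)$, with $\sum m_i = 2n$. The polynomial
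\[
f \ = \ x^{2n} + q_2x^n + q_4
\]
has at most nine terms, and it vanishes to order $\ge m_i$ at $x_i$ for $i < 2n$. Hence $2n - m_{2n} \le 8$. By Remark \ref{adm.general}, the only possibility is that $n = 5$, that $m_{10} = 2$, and that the curve passes through exactly eight of the other nine points. Let $s_1,\ldots,s_8$ be the elementary symmetric functions of the corresponding eight $x_i$. The coefficients of $x^9$ and $x^8$ in $f$ vanish, and this determines its remaining quadratic factor:
\[
f \ = \ (x^8 - s_1x^7 + s_2x^6 - \cdots + s_8) \, (x^2 + s_1x + s_1^2 - s_2).
\]
On the other hand $f(0) = q_4(0) = m^4$, since $(0,m^2)$ is a double point. As $p \ge 19$ divides $m$ but not $s_8$, it follows that $p^4$ divides $s_1^2 - s_2$. But $s_1 < 1^2 + \cdots + 9^2 = 285$, and so
\[
0 \ < \ s_1^2 - s_2 \ < \ 285^2 \ < \ 19^4 .
\]
This contradiction proves \ref{admissible} (ii).
\end{proof}

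\begin{proof}[Proof of Theorem \ref{ThmB}]
The field $k$ contains $\QQ$ or some $\FF_p(t)$, so we may assume that it is one of these. It is enough to find a completion $K$ of $k$, and a point $P_* = (x_i^*;w_i^*;0)$ satisfying the hypotheses of Theorem \ref{local}, such that each equation $z^2 + \beta z = w_i^*$ has a root in $\OO$. Indeed, the $(x_i,z_i) \in \OO^{4n}$ with
\[
(x_i; \, z_i^2 + \beta z_i; \, 0) \ \equiv \ P_* \pmod{\varpi^{e+1}}
\]
then form a non-empty open subset of $K^{4n}$. By Lemma \ref{multiplier} and Remark \ref{adm.general}, after removing a proper Zariski closed set we may suppose that $c \ne 0$, that $2z_i + \beta \ne 0$ for all $i$, and that admissibility holds. What is left is still open and non-empty, and Theorem \ref{local} and Proposition \ref{reduction} apply to each of its points. Its $k$-points are Zariski dense, since $k$ is dense in $K$.

For $k = \QQ$ the point $P_*$ of the previous proof will do. In positive characteristic its matrix has finite order, so we use a different family of points of $\cZ$. Choose distinct elements $x_1,\ldots,x_{2n}$, $\alpha_1,\ldots,\alpha_{n-2}$ of $\overline{\FF}_p$, and put $A = \prod (x - \alpha_j)$. Given a monic polynomial $B$ of degree $n$ that is prime to $A$, set
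\[
P_B \ = \ \big( x_i; \ B(x_i)/A(x_i); \ 0 \big).
\]
If $f,g$ have degree $< n$ and $fA - gB$ vanishes at every $x_i$, then $fA = gB$, and so $f = g = 0$. Hence $\delta(P_B) \ne 0$, and $P_B \in \cZ$. By Lemmas \ref{sigma} and \ref{multiplier}, together with (\ref{det}) and (\ref{M}),
\[
\tr M(P_B) \ = \ \Big( \sum_j r_j \Big) \Big( \sum_j r_j^{-1} \Big) - 2, \qquad \text{where} \quad r_j = \frac{B(\alpha_j)^2}{\Pi(\alpha_j)}.
\]
The $n - 2 \ge 3$ values $B(\alpha_j)$ can be prescribed independently. So this trace is a non-constant rational function $\phi(B)$ of the coefficients of $B$.

Fix $B_0$ over $\overline{\FF}_p$, prime to $A\Pi$, with $\phi(B_0) \ne \pm 2$. Each of the equations $z^2 + \beta z = B_0(x_i)/A(x_i)$ has two distinct roots. Let $\FF_q$ be a finite field containing these roots, the $x_i$, the $\alpha_j$ and the coefficients of $B_0$. Let $K \cong \FF_q((\varpi))$ be the completion of $\FF_p(t)$ at a place with residue field $\FF_q$. Since $\phi$ is non-constant, there is a monic $B \in \OO[x]$ of degree $n$ with $B \equiv B_0 \pmod \varpi$ and $\phi(B) \ne \phi(B_0)$. Then $\phi(B) \notin \FF_q$, so $\phi(B)$ is transcendental over $\FF_p$, and $M(P_B)$ has infinite order. By Hensel's lemma, $P_* = P_B$ has all the required properties.
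\end{proof}

\begin{proof}[Proof of Corollary \ref{CorC}]
On a surface, a Seshadri constant is either rational or equal to $\sqrt{L^2}$ (\cite{Primer}, \S 2.1), so its square is rational. Conversely, every positive rational value occurs on $\PP^2$. Given a positive integer $d$ that is not a square, choose a solution of the Pell equation $r^2 - ds^2 = 4$ in positive integers, and take $n = r + 2 \ge 5$. Then $n(n-4) = ds^2$. So the positive rational multiples of the divisor $L$ in Theorem \ref{ThmB} realize all positive rational multiples of $\sqrt d$.
\end{proof}

For the last corollary we use a theorem of Cutkosky, Ein and Lazarsfeld (\cite{CEL}, Theorem 3.2). Let $\JJ$ be an ideal sheaf on $\PP^3$, and let $\nu$ be its blow-up, with exceptional divisor $E_\JJ$. The theorem asserts that $\reg(\JJ^j)/j$ converges to the least real number $s(\JJ)$ for which $s(\JJ) \cdot \nu^*h - E_\JJ$ is nef, $h$ being the hyperplane class. It is stated over uncountable algebraically closed fields, but both quantities are unchanged by field extension.

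\begin{proof}[Proof of Corollary \ref{CorD}]
Take $X$ and $L$ as in Theorem \ref{ThmB}, write $\eps = \eps(L;o)$, and embed $X$ by a very ample multiple $bL$. The cone over $X$ with vertex $o$ has dimension at most three. As $k$ is infinite, we can project to $\PP^3$ from a centre that is defined over $k$ and misses this cone. This gives a finite map $f : X \lra \PP^3$ which is a closed immersion over a neighbourhood of $y = f(o)$. Let $V = f(X)$, and set
\[
\JJ \ = \ \II_V + \mathfrak m_y^r, \qquad \text{where} \quad r \ \ge \ b \, \eps \cdot \deg V .
\]
Since $-E_\JJ$ is ample for $\nu$, the invariant $s(\JJ)$ is the supremum of the ratios $(E_\JJ \cdot \tilde\Gamma)/\deg \Gamma$, where $\Gamma \subset \PP^3$ is an irreducible curve through $y$ and $\tilde\Gamma$ is its proper transform. The numerator is the colength of the ideal generated by $\JJ$ on the normalization of $\Gamma$. If $\Gamma \not\subset V$, the ratio is therefore at most $\deg V$, by B\'ezout's theorem. The curves $\Gamma \subset V$ through $y$ are the birational images of the curves $\Gamma_0 \subset X$ through $o$, and for these the ratio equals
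\[
\frac{r \cdot \mult_o \Gamma_0}{b \, (L \cdot \Gamma_0)} .
\]
By our choice of $r$ it follows that $s(\JJ) = r/(b\,\eps)$, which is irrational.
\end{proof}

\begin{remark} \textbf{(What remains open).}
Over $\overline{\FF}_p$ every point all of whose iterates under $\Phi$ are defined is periodic, so Proposition \ref{nef} gives nothing. We do not know whether irrational Seshadri constants exist over these fields, which are the only algebraically closed fields left out of Theorem \ref{ThmB}. Nor does our method decide whether Nagata's inequality holds for some set of ten points of $\PP^2(\overline{\QQ})$. \qed
\end{remark}

\end{document}
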